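\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\renewcommand{\H}{\mathbb H}
\newcommand{\calT}{\mathcal T}
\newcommand{\calX}{\mathcal X}
\newcommand{\calG}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\dhyp}{d_{\mathrm{hyp}}}
\DeclareMathOperator{\Syst}{Syst}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\cross}{cr}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Currents, Entropy, and Hyperbolic Length]
{Currents, Entropy, and the Optimal\\ Comparison with Hyperbolic Length}
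\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the intersection function of a geodesic current with positive systole and entropy $h$ on a closed surface is at least $1/(2h)$ times the length function of some hyperbolic metric. The constant $2$ is optimal in every genus. This is a sharp form of the lower bound in the bilipschitz theorem of Burger, Iozzi, Parreau and Pozzetti. For currents of systole one in genus $g$ the best factor is $1/(4\log g+O(1))$. We also show that a Riemannian surface of volume entropy $h$ admits a $2h$-Lipschitz homotopy equivalence to a hyperbolic surface, and we give an application to the Hitchin and maximal character varieties and their boundaries.
\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a closed oriented surface of genus $g\geq2$ and $\calT(S)$ its Teichm\"uller space. A geodesic current $\mu$ on $S$ gives each closed geodesic $c$ a length $i(\mu,c)$, and the infimum of these lengths is the systole $\Syst(\mu)$. Length functions of this kind include those of all Riemannian metrics \cite{MGT} and those of Hitchin and maximal representations \cite{MZ}.

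Burger, Iozzi, Parreau and Pozzetti \cite[Theorem~1.3 and Corollary~1.5]{BIPP} proved that if $\Syst(\mu)>0$ and $X\in\calT(S)$, then there are constants $0<c_1\leq c_2$ with
\begin{equation}\label{eq:bilip}
c_1\,\ell_X(c)\leq i(\mu,c)\leq c_2\,\ell_X(c)\qquad\text{for all closed geodesics }c\,.
\end{equation}
The upper bound holds for every current. It is the lower bound that uses the systole, and that leads to their domain of discontinuity for the mapping class group. Their constant $c_1$ comes from a compactness argument, and our purpose is to find its size. Since a fixed $X$ may be arbitrarily badly adapted to $\mu$, the quantity to estimate is
\[
c_1(\mu):=\sup_{X\in\calT(S)}\ \inf_c\ \frac{i(\mu,c)}{\ell_X(c)}\,.
\]

\subsection{The optimal constant}
The \emph{entropy} of a current with positive systole is
\[
h(\mu):=\limsup_{t\to\infty}\frac1t\log\#\{c:\,i(\mu,c)\leq t\}\,.
\]
Hyperbolic metrics have entropy one, so $c_1(\mu)\leq1/h(\mu)$. Our main result says that, up to a factor $2$, entropy is the only obstruction.

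\begin{Theorem}\label{thm:main}
Let $\mu$ be a geodesic current on $S$ with $\Syst(\mu)>0$. Then there is $X\in\calT(S)$ such that
\[
\ell_X(c)\leq 2\,h(\mu)\,i(\mu,c)\qquad\text{for all closed geodesics }c\,.
\]
In particular
\[
\frac1{2h(\mu)}\leq c_1(\mu)\leq\frac1{h(\mu)}\,.
\]
In no genus can the constant $2$ be replaced by a smaller one.
\end{Theorem}

The closest earlier result known to us is due to Sapir \cite{Sap1}. She compares $\mu$ with the hyperbolic metric that minimizes its length, for simple curves in a thick component of that metric and with constants depending on $g$. For Hitchin representations in $\PSL(3,\R)$, Tholozan \cite{Tho} showed that the Hilbert length dominates a hyperbolic length. Theorem~\ref{thm:main} concerns all closed curves, and its constant is independent of $\mu$ and of $g$.

\begin{Remark}
\begin{enumerate}
\item Thurston's asymmetric distance extends to currents with positive systole once these are normalized to have entropy one; see \cite{Sap2} for the symmetrized version. By Theorem~\ref{thm:main}, the supremum of the distances from such a current to $\calT(S)$ is exactly $\log 2$.
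\item No such estimate exists for $c_2$. If $c$ is simple, the currents $\mu+N\delta_c$ have entropy and systole bounded away from $0$ and $\infty$. Their self-intersection tends to infinity with $N$, while \eqref{eq:bilip} bounds it by $c_2^2$ times a function of $g$.
\end{enumerate}
\end{Remark}

\subsection{The constant in terms of the systole}
We can also answer the question in terms of the hypothesis of \cite{BIPP} alone.

\begin{Theorem}\label{thm:syst}
Every geodesic current $\mu$ on $S$ with positive systole satisfies
\[
c_1(\mu)\geq\frac{\Syst(\mu)}{4\log g+20}\,.
\]
For every $g\geq2$ there is such a current with $c_1(\mu)\leq\Syst(\mu)/(4\log g)$.
\end{Theorem}

We do not determine the best additive constant. The passage from Theorem~\ref{thm:main} to Theorem~\ref{thm:syst} requires a bound on $h(\mu)\Syst(\mu)$. Bounds depending only on $g$ are due to Sabourau \cite{Sab} for Riemannian metrics and to Martone and Zhang \cite{MZ} for currents. The constant in \cite{MZ} is exponential in $g$, so we prove the estimate that we need in \S\ref{sec:syst}.

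\subsection{Lipschitz maps}
For Riemannian metrics the comparison of lengths is realized by a map.

\begin{Theorem}\label{thm:riem}
Let $m$ be a Riemannian metric on $S$ with volume entropy $h(m)$. Then there are a hyperbolic metric $X$ on $S$ and a $2h(m)$-Lipschitz map $(S,m)\to(S,X)$ homotopic to the identity. The constant $2$ is optimal in every genus.
\end{Theorem}

No curvature assumption is made. The theorem is a Lipschitz counterpart of Katok's inequality \cite{Kat}, which says that a metric of entropy one has at least the area of a hyperbolic metric.

\subsection{The Weyl chamber length boundary}\label{ss:weyl}
Let $\Gamma<\PSL(2,\R)$ be a cocompact lattice and $\calX(\Gamma,G)$ the character variety of Hitchin representations in $G=\PSL(n,\R)$ or of maximal representations in $G=\Sp(2n,\R)$. We use the notation of \cite[\S1.3 and \S7]{BIPP}. Thus $\lambda$ is the Jordan projection, the norm on the Weyl chamber is $x_1-x_n$, respectively $x_1+\dots+x_n$, and $\Omega(\Gamma,G)$ is the positive systole part of the boundary $\partial\calX(\Gamma,G)$. For a Weyl chamber valued length function $L$, let $h(L)$ be the entropy of $\|L\|$ on a torsion-free normal subgroup of finite index.

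\begin{Corollary}\label{cor:weyl}
Suppose that $L=\lambda\circ\rho$ with $[\rho]\in\calX(\Gamma,G)$, or that $[L]\in\Omega(\Gamma,G)$. Then there is a discrete faithful representation $j\colon\Gamma\to\PSL(2,\R)$ with
\[
\ell_{\mathrm{hyp}}(j(\gamma))\leq2\,h(L)\,\|L(\gamma)\|\qquad\text{for all hyperbolic }\gamma\in\Gamma\,.
\]
If $\Gamma$ is a triangle group, one can take for $j$ the inclusion, and the inequality holds on all of $\partial\calX(\Gamma,G)$.
\end{Corollary}

This makes the lower bound of \cite[Corollary~1.10(2)]{BIPP} explicit, uniformly in $\Gamma$ and $n$.

\subsection{Outline of the paper}
In \S\ref{sec:prelim} we reduce currents to weighted systems of curves and describe their dual quadrangulations.

In \S\ref{sec:short} we consider a cell decomposition of $S$ with lengths on its edges and angles at its corners. The boundary of a face, drawn in $\H$ with these data, need not close up. We show that if the error always turns the circle at infinity clockwise, the edges can be shortened until all faces close up. This is a discrete relative of the Ahlfors--Schwarz lemma.

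In \S\ref{sec:angles} we define angles on the dual quadrangulation as probabilities, and verify that they satisfy this condition when lengths are multiplied by twice the entropy. The probabilities are given by Patterson's weights, which also underlie the barycenter method \cite{BCG}. Reading angles off a family of measures was suggested by Thurston's connection on a foliated circle bundle (see \cite{AMN}) and by Banchoff's description of curvature as an average index \cite{Ban}.

Theorems~\ref{thm:main} and~\ref{thm:riem} are proved in \S\ref{sec:proofs}, Theorem~\ref{thm:syst} in \S\ref{sec:syst}, and Corollary~\ref{cor:weyl} in \S\ref{sec:weyl}.

\section{Preliminaries on currents and wall systems}\label{sec:prelim}

Until \S\ref{sec:weyl} we write $\Gamma=\pi_1(S)$, and we fix an auxiliary hyperbolic metric on $S$. We use the following standard facts.

The intersection form is continuous, weighted multicurves are dense in the space of currents, and the space of projective currents is compact \cite{Bon}. By \cite[Theorem~1.3]{BIPP}, $\Syst(\mu)>0$ if and only if $i(\mu,\nu)>0$ for all currents $\nu\neq0$. Therefore, if $\mu_n\to\mu$ and $\Syst(\mu)>0$, then $i(\mu_n,c)/i(\mu,c)\to1$ uniformly in $c$, and
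\begin{equation}\label{eq:cont}
h(\mu_n)\to h(\mu)\,,\qquad\Syst(\mu_n)\to\Syst(\mu)\,.
\end{equation}

If $\Gamma$ acts properly and cocompactly by isometries on a proper geodesic space, the exponential growth rate of an orbit equals that of the conjugacy classes, counted by minimal or by stable translation length \cite{CK}. See also \cite{Glo} for currents.

We call a representation $\Gamma\to\PSL(2,\R)$ \emph{Fuchsian} if it is discrete and faithful. By Goldman's theorem \cite{Gol} this holds exactly when its Euler number is $\pm(2g-2)$. In particular a limit of Fuchsian representations is Fuchsian.

\medskip
A \emph{wall system} $M$ is a finite family of closed curves on $S$, with positive weights and with only transverse double points, such that
\begin{itemize}
\item the components of $S\smallsetminus M$ are discs;
\item the lifts of the curves to $\wt S$, called \emph{walls}, are properly embedded lines, any two of which meet at most once.
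\end{itemize}
The walls cut $\wt S$ into compact polygons, called \emph{regions}. For regions $v,o$ let $d_M(v,o)$ be the total weight of the walls separating them. The dual cell decomposition $M^*$ has a vertex in each disc and a square around each double point. The corners of squares at a vertex correspond to the corners of the disc containing it.

\begin{Lemma}\label{lem:walls}
Let $v,o$ be regions of a wall system.
\begin{enumerate}
\item Some path from $v$ to $o$ crosses only the walls separating them, each once.
\item There are at most two corners of $v$ at which exactly one of the two walls separates $v$ from $o$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) Take a path in general position with the fewest crossings. Suppose that $p,q$ are consecutive crossings with the same wall $\ell$. Replace the part between them by an arc running alongside $\ell$. A wall crossed by this arc meets $\ell$ once, between $p$ and $q$. It thus separates $p$ from $q$ and was crossed by the part removed. The number of crossings has dropped by at least two, a contradiction.

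(2) Otherwise $v$ has four sides, in cyclic order and on walls $\ell_1,\dots,\ell_4$, such that $\ell_1,\ell_3$ separate $v$ from $o$ and $\ell_2,\ell_4$ do not. Draw an arc across $v$ through the first and third sides, and join its two ends to a point of $o$ by paths as in (1). These paths do not return to $v$, and the resulting loop misses $\ell_2$ and $\ell_4$. Its winding numbers about the second and fourth sides differ by one. But both vanish, since $\ell_2$ and $\ell_4$ are unbounded.
\end{proof}

By (1), $d_M$ is the path metric on the lifted $1$-skeleton of $M^*$, when each edge has as length the weight of the wall it crosses. Let $h(M)$ be the exponential growth rate of its balls.

\begin{Example}\label{ex:multi}
Let $\mu$ be a weighted sum of distinct primitive closed geodesics with $\Syst(\mu)>0$. A small perturbation removing the multiple points gives a wall system $M$. If $\gamma\in\Gamma$ represents $c$, then $d_M(v,\gamma^nv)/n\to i(\mu,c)$. Hence $h(M)=h(\mu)$.
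\end{Example}

\section{Lengths, angles and length shortening}\label{sec:short}

Let $\H$ be the disc model, with center $0$ and boundary $\R/2\pi\mathbb Z$. The universal cover $\wt G$ of $\PSL(2,\R)$ acts on $\H$ by isometries and on $\R$ by increasing diffeomorphisms. We write $A\leq B$ if $A(\theta)\leq B(\theta)$ for all $\theta\in\R$. This order is closed and is preserved by left and right multiplication. We also write $|A|:=\dhyp(0,A0)$.

Let $R(\phi)$ be the rotation $\theta\mapsto\theta+\phi$, so that $z:=R(2\pi)$ generates the center of $\wt G$. Let $T(l)$ be the flow of $-\sin\theta\,\partial_\theta$, which translates by $l$ along a diameter. Observe that
\begin{equation}\label{eq:flip}
R(\pi)\,T(l)=T(-l)\,R(\pi)\,.
\end{equation}

Consider a finite cell decomposition of $S$ with a length $l_e\geq0$ on each edge and a real number, called its angle, at each corner. Suppose that along the oriented boundary of a face $f$ we read the lengths and angles $l_1,\alpha_1,\dots,l_k,\alpha_k$. The \emph{holonomy} of $f$ is
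\[
H_f:=z^{-1}\,T(l_1)R(\pi-\alpha_1)\cdots T(l_k)R(\pi-\alpha_k)\,.
\]
It is defined up to conjugation, and equals $1$ for the data of a hyperbolic polygon.

\begin{Proposition}\label{prop:short}
Assume that the angles at each vertex add up to at most $2\pi$, and that $H_f\leq1$ for each face $f$. Then there are a Fuchsian representation $\rho$ and a $\rho$-equivariant map $F$ from the vertices in $\wt S$ to $\H$ such that $\dhyp(F(v),F(v'))\leq l_e$ whenever $v,v'$ are the endpoints of a lift of $e$.
\end{Proposition}

\begin{proof}
By a \emph{configuration} we mean elements $A_e\in\wt G$, indexed by the oriented edges, and integers $n_f$, indexed by the faces, such that
\[
A_{\bar e}=A_e^{-1},\qquad|A_e|\leq l_e\,,\qquad\sum_fn_f=2g-2\,,\qquad K_f:=z^{n_f}A_{e_1}\cdots A_{e_k}\leq1\,,
\]
where $e_1,\dots,e_k$ is the oriented boundary of $f$. Every oriented edge occurs exactly once in these boundaries.

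\smallskip
\emph{Step 1: configurations exist.} Increasing an angle decreases the holonomy, so we may assume that all angle sums equal $2\pi$. Mark one corner at each vertex. Assign numbers $\phi(e)$ to the outgoing edges so that, counterclockwise across a corner of angle $\alpha$, $\phi$ increases by $\alpha$, or by $\alpha-2\pi$ if the corner is marked. Put
\[
B_e:=R(\phi(e))\,T(l_e)\,R(\pi-\phi(\bar e))\,.
\]
Then $B_eB_{\bar e}=z$ by \eqref{eq:flip}. The product of the $B_e$ around $f$ is conjugate to $z^{1+m_f}H_f$, where $m_f$ is the number of marked corners of $f$. Choose one orientation $e$ of each edge and put $A_e:=z^{-1}B_e$ and $A_{\bar e}:=B_{\bar e}$. If $k_f$ of the chosen oriented edges occur in $\partial f$, put $n_f:=k_f-1-m_f$. Then $K_f$ is conjugate to $H_f$, and $\sum n_f=-\chi(S)$.

\smallskip
\emph{Step 2: some configuration minimizes $\sum|A_e|$.} Multiplying $A_e$ by a power of $z$ can be compensated by a change of the $n_f$ that keeps their sum. So we may confine the $A_e$ to a compact set. The conditions $K_f\leq1$ then bound the $n_f$ from above, and since their sum is fixed they take finitely many values. Hence the minimum is attained.

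\smallskip
\emph{Step 3: in a minimizer, if $K_f\neq1$ then $|A_e|=0$ for all edges $e$ of $f$.} Suppose not. Put $C_j:=A_{e_1}\cdots A_{e_j}$ and $x_j:=C_j0$, so that $x_0=0$ and $x_k=K_fx_0$. Given an orientation-preserving identification of $\H$ with the upper half plane, let $U(\eps)$ be the one-parameter subgroup of $\wt G$ acting by $x\mapsto x+\eps$. Then $U(\eps)\geq1$ for $\eps\geq0$. We claim that the identification and an index $j$ can be chosen so that
\begin{equation}\label{eq:push}
\re x_j<\re x_{j-1}\qquad\text{and}\qquad U(\eps)K_f\leq1\quad\text{for small }\eps>0\,.
\end{equation}
If $K_f$ has no fixed point in $\R$, the second condition holds for every identification, and the first can be arranged for any $j$ with $x_j\neq x_{j-1}$. If $K_f$ has a fixed point, it is parabolic, because it is nontrivial and moves no point forwards. So $K_f=U(-b)$ with $b>0$ in a suitable identification. The second condition then holds for $\eps\leq b$. The first holds for some $j$, since $\re x_k=\re x_0-b$.

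Now replace $A_{e_j}$ by $A':=C_{j-1}^{-1}U(\eps)C_{j-1}A_{e_j}$, and $A_{\bar e_j}$ by the inverse of $A'$. The first replacement changes $K_f$ to $U(\eps)K_f\leq1$. The second decreases $A_{\bar e_j}$, and so can only decrease the product in which it occurs, whether or not this is $K_f$. We have thus obtained a configuration. By \eqref{eq:push},
\[
|A'|=\dhyp(x_{j-1},x_j+\eps)<\dhyp(x_{j-1},x_j)=|A_{e_j}|
\]
for small $\eps$, which contradicts minimality.

\smallskip
\emph{Step 4: in a minimizer, all $K_f=1$.} Suppose that $K_f\neq1$. By Step~3 the $A_e$ around $f$ are rotations, and $K_f=R(-b)$ with $b>0$. Let $e$ be an edge of $f$ with a different face $f'$ on its other side. Replacing $A_e$ by $R(b)A_e$ gives a minimizer with the same numbers $|A_e|$ and with $K_{f'}\neq1$. So Step~3 applies to $f'$ as well. Since $S$ is connected, we find that all the $A_e$ are rotations. They commute, and hence $\prod_fK_f=z^{2g-2}$. This is impossible, as every $K_f\leq1$.

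\smallskip
In a minimizer the images of the $A_e$ in $\PSL(2,\R)$ therefore form a cocycle, which defines a representation $\rho$. The obstruction to lifting it to $\wt G$ is represented by $(-n_f)$. So $\rho$ has Euler number $\pm(2g-2)$ and is Fuchsian. Define $F(v):=A_{e_1}\cdots A_{e_n}0$, where $e_1,\dots,e_n$ is the projection of any edge path from a base vertex to $v$.
\end{proof}

\section{Angles on a wall system}\label{sec:angles}

We begin with a differential inequality that controls the holonomy of a square.

\begin{Lemma}\label{lem:square}
Let $\alpha(s,t)$ be a smooth function on $[0,a]\times[0,b]$ with
\begin{equation}\label{eq:sg}
4\sin\alpha+\alpha_{st}\geq2\,|\alpha_se^{i\alpha}+\alpha_t|\,.
\end{equation}
Then a square with the successive lengths and angles
\[
2a,\ \ \pi-\alpha(a,0),\ \ 2b,\ \ \alpha(a,b),\ \ 2a,\ \ \pi-\alpha(0,b),\ \ 2b,\ \ \alpha(0,0)
\]
has holonomy $H\leq1$.
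\end{Lemma}

\begin{proof}
Put
\[
W(s,t):=T(2s)\,R(\alpha(s,0))\,T(2t)\,R(-\alpha(s,t))\,T(-2s)\,.
\]
By \eqref{eq:flip} we have $H=W(a,b)W(0,b)^{-1}$. So it suffices to show that $W$ is nonincreasing in $s$.

We identify the Lie algebra of $\wt G$ with a space of vector fields on $\R$, written as functions of $\theta$. The adjoint action is the push-forward, and so preserves nonpositive fields. Its derivative along the flow of $\xi$ sends $\zeta$ to $\xi'\zeta-\xi\zeta'$. Let
\[
\xi:=-2\sin\theta\,,\qquad\zeta:=-2\sin(\theta-\alpha)-\alpha_t\,.
\]
Then $W^{-1}W_t=\Ad_{T(2s)}\zeta$, and $(W^{-1}W_t)_s$ is the image under $\Ad_{T(2s)}$ of
\[
\zeta_s+\xi'\zeta-\xi\zeta'=-4\sin\alpha-\alpha_{st}+2\alpha_s\cos(\theta-\alpha)+2\alpha_t\cos\theta\,.
\]
By \eqref{eq:sg} this field is nonpositive. Hence so is $(W_sW^{-1})_t=\Ad_W(W^{-1}W_t)_s$. Since $W(s,0)=1$, it follows that $W_sW^{-1}\leq0$.
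\end{proof}

The next lemma is where the constant $2$ of Theorem~\ref{thm:main} is needed.

\begin{Lemma}\label{lem:prob}
Let $m_{++},m_{+-},m_{-+},m_{--}>0$, and put
\[
N:=m_{+-}e^{s-t}+m_{-+}e^{t-s},\qquad D:=m_{++}e^{s+t}+m_{--}e^{-s-t},\qquad p:=\frac N{N+D}\,.
\]
Then $\alpha:=\pi p$ satisfies \eqref{eq:sg} on $\R^2$.
\end{Lemma}

\begin{proof}
Put $x:=N_s/N=-N_t/N$ and $y:=D_s/D=D_t/D$. Then $|x|,|y|\leq1$, $x_t=x^2-1$ and $y_t=1-y^2$. With $k:=\pi p(1-p)$ we obtain
\[
\alpha_s=k(x-y)\,,\qquad\alpha_t=-k(x+y)\,,\qquad\alpha_{st}=-2k\big(1-px^2-(1-p)y^2\big)\,.
\]
Writing $q:=\sin^2(\alpha/2)$, we have
\[
|\alpha_se^{i\alpha}+\alpha_t|=2k\sqrt{qx^2+(1-q)y^2}\leq k\big(1+qx^2+(1-q)y^2\big)\,.
\]
Therefore
\[
2\,|\alpha_se^{i\alpha}+\alpha_t|-\alpha_{st}\leq4k+2k(q-p)(x^2-y^2)\leq4k\big(1+\tfrac12|q-p|\big)\,,
\]
and it remains to prove that $\sin\pi p\geq k(1+\frac12|q-p|)$. Both sides are invariant under $p\mapsto1-p$, so let $p\leq\frac12$. On $[0,\pi/4]$ the function $\sin$ is concave and $\sin^2$ is convex, which gives $2p^2\leq q\leq p$. Hence
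\[
(1-p)\big(1+\tfrac12|q-p|\big)\leq1-\tfrac12p-\tfrac32p^2+p^3\leq1-2p^2\leq1-\frac{\pi^2p^2}6\leq\frac{\sin\pi p}{\pi p}\,.\qedhere
\]
\end{proof}

\begin{Proposition}\label{prop:walls}
For every wall system $M$ there are a Fuchsian representation $\rho$ and a $\rho$-equivariant map $F$ from the set of regions to $\H$ such that
\[
\dhyp(F(v),F(v'))\leq2\,h(M)\,d_M(v,v')\qquad\text{for all }v,v'\,.
\]
\end{Proposition}

\begin{proof}
Fix $\eta>h(M)$. For a region $v$, let $P_v$ be the probability measure on the set of regions with $P_v(o)$ proportional to $e^{-\eta d_M(v,o)}$. We give an edge of $M^*$ that crosses a wall of weight $w$ the length $2\eta w$. We give a corner of $v$, at which the walls $\ell,\ell'$ meet, the angle
\[
\pi\,P_v\{o:\,\text{exactly one of $\ell,\ell'$ separates $o$ from $v$}\}\,.
\]
These data are $\Gamma$-invariant. By Lemma~\ref{lem:walls}(2) the angles at each vertex add up to at most $2\pi$.

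Consider the square around a crossing of walls $\ell,\ell'$ of weights $w,w'$, and put $a:=\eta w$ and $b:=\eta w'$. Label its vertices counterclockwise by $(0,0)$, $(a,0)$, $(a,b)$, $(0,b)$, so that the first edge crosses $\ell$. For a region $o$ let $\sigma(o)=1$ if $\ell$ separates $o$ from the vertex $(0,0)$, and $\sigma(o)=-1$ otherwise. Define $\sigma'$ in the same way using $\ell'$. At each vertex $(s,t)$ of the square,
\[
\eta\,d_M((s,t),o)=\eta\,d_M((0,0),o)-s\,\sigma(o)-t\,\sigma'(o)\,.
\]
Let $m_{\pm\pm}$ be the $P_{(0,0)}$-probabilities of the four values of $(\sigma,\sigma')$. They are positive, since the four vertices realize these values. With $p$ as in Lemma~\ref{lem:prob} we get $P_{(s,t)}\{\sigma\neq\sigma'\}=p(s,t)$ at each vertex. The event defining the angle is $\{\sigma\neq\sigma'\}$ at $(0,0)$ and $(a,b)$, and its complement at the other two vertices. So the square carries exactly the data of Lemma~\ref{lem:square} for $\alpha=\pi p$. By the two lemmas its holonomy is at most $1$.

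Proposition~\ref{prop:short} and Lemma~\ref{lem:walls}(1) now give the assertion with $\eta$ in place of $h(M)$. Normalize $F$ to send a base region to $0$, let $\eta\to h(M)$, and pass to a convergent subsequence.
\end{proof}

\section{Currents and Riemannian metrics}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose first that $\mu$ is a weighted multicurve. Apply Proposition~\ref{prop:walls} to the wall system of Example~\ref{ex:multi}, and let $X$ be the hyperbolic structure given by $\rho$. If $\gamma$ represents $c$, then
\[
\ell_X(c)=\lim_{n\to\infty}\tfrac1n\,\dhyp(F(v),F(\gamma^nv))\leq2\,h(\mu)\,i(\mu,c)\,.
\]
In general, take weighted multicurves $\mu_n\to\mu$ and the corresponding structures $X_n$. By \eqref{eq:cont} each closed geodesic has bounded length on the $X_n$. So a subsequence converges in $\calT(S)$, and its limit has the required property.

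To see that $2$ is optimal, take a chain $b_1,\dots,b_{2g+1}$ of simple closed geodesics, in which consecutive curves meet once and all other pairs are disjoint. Put
\[
\mu_\eps:=\delta_{b_1}+\dots+\delta_{b_{2g-1}}+\eps\,\delta_{b_{2g}}\,.
\]
The union $b_1\cup\dots\cup b_{2g}$ is a graph with $4g-2$ edges, one of which is $b_{2g}$, and its complement is a disc. The dual graph is thus a rose with one petal of length $\eps$ and $4g-3$ petals of length $1$. Since $\sum_{k\in\mathbb Z}e^{-\eta\eps|k|}=\coth(\eta\eps/2)$, counting words in the petals gives
\[
\sum_oe^{-\eta d_M(v,o)}\leq\coth(\eta\eps/2)\sum_{n\geq0}\big((8g-6)\,e^{-\eta}\coth(\eta\eps/2)\big)^n\,.
\]
For $\eta=\log(1/\eps)$ the ratio of this series is at most $(8g-6)(\eps+2/\eta)$. Hence $h(\mu_\eps)\leq\log(1/\eps)$ for small $\eps$.

Suppose that $\ell_X\leq C\,h(\mu_\eps)\,i(\mu_\eps,\cdot)$ for some $X$. We have $i(\mu_\eps,b_{2g})=1$ and $i(\mu_\eps,b_{2g+1})=\eps$, and these two curves cross. The collar lemma \cite[Chapter~4]{Bus} gives
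\[
1\leq\sinh\big(\tfrac C2\log\tfrac1\eps\big)\,\sinh\big(\tfrac C2\,\eps\log\tfrac1\eps\big)\,.
\]
If $C<2$, the right hand side tends to $0$ with $\eps$, a contradiction.
\end{proof}

For a finite family $M$ of closed curves with only transverse double points, let $\cross(M,c)$ be the least number of crossings with $M$ of a loop that is homotopic to $c$ and avoids the double points. We use Schrijver's description of tight systems \cite{Sch91} (see also \cite{Sch92}) in the following form.
\begin{quote}
\emph{By smoothing some double points of $M$ and erasing contractible curves, one can obtain a family $M'$ of primitive curves, with the least number of double points allowed by their homotopy classes, such that $\cross(M',\cdot)=\cross(M,\cdot)$.}
\end{quote}
Comparison with geodesics shows that this least number is the number of $\Gamma$-orbits of pairs of lifts with linked endpoints. So the lifts of $M'$ are embedded and meet at most once. If $\cross(M,c)>0$ for all essential $c$, the complement of $M'$ consists of discs, and any choice of weights makes $M'$ a wall system.

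\begin{proof}[Proof of Theorem~\ref{thm:riem}]
Fix $\eps>0$. There are a finite graph $\calG\subset S$ with $\eps$-dense vertex set and a number $a>0$ with the following properties. Every edge has $m$-length at most $a$. Every face is a disc with an even number of sides. If all edges are given length $a$, then
\[
d_\calG\leq(1+\eps)\,d_m+\eps
\]
on the vertices in $\wt S$. To construct $\calG$, fix a small $r>0$, take a $\delta$-dense finite set with $\delta\ll\eps r$, and join its points at distance at most $r$ by geodesic segments. Make all crossings vertices. Then, for $a$ small, cut each edge into an even number of equal pieces of length just below $a$.

In each face join the midpoints of opposite sides by arcs in general position, any two crossing once. The arcs form a family $M$ of closed curves that meets each edge once. The number of arcs separating two corners of a face is their combinatorial distance along its boundary. So an essential loop crossing $M$ in $n$ points is homotopic to a loop of at most $n$ edges. This shows that $a\cross(M,c)\geq\ell_m(c)$.

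Let $M'$ be given by Schrijver's theorem, with the smoothings done away from $\calG$, and give its curves the weight $a$. Translation lengths for $d_{M'}$ are at least those for $d_m$, so $h(M')\leq h(m)$. Each edge of $\calG$ crosses $M'$ at most once. Thus Proposition~\ref{prop:walls} yields a Fuchsian representation $\rho_\eps$ and an equivariant map $F_\eps$, defined on the lifted vertices of $\calG$, with
\[
\dhyp(F_\eps(x),F_\eps(y))\leq2\,h(m)\big((1+\eps)\,d_m(x,y)+\eps\big)\,.
\]
Normalize $F_\eps$ to send a vertex near a fixed point of $\wt S$ to $0$, and let $\eps\to0$. By the Arzel\`a--Ascoli argument, a subsequence converges to a Fuchsian representation and an equivariant $2h(m)$-Lipschitz map $\wt S\to\H$. This descends to the required map.

For optimality, take the metric rose dual to $\mu_\eps$ and fill each face with a round hemisphere of the same boundary length. This creates no shortcut, so the resulting surface has length function $i(\mu_\eps,\cdot)$. It can be smoothed while changing all these lengths by factors uniformly close to $1$. A constant smaller than $2$ would therefore contradict the last part of the proof of Theorem~\ref{thm:main}.
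\end{proof}

\section{From entropy to systole}\label{sec:syst}

\begin{Lemma}\label{lem:syst}
If $\Syst(\mu)>0$, then $h(\mu)\Syst(\mu)\leq2\log(125g)$.
\end{Lemma}

\begin{proof}
Ergodic measures of full support are dense among the invariant measures of the geodesic flow \cite{Sig}. By \eqref{eq:cont} we may thus assume that $\mu$ has full support and no atoms. Let $d(x,y)$ be the mass of the geodesics crossing the segment $[x,y]\subset\H=\wt S$, as in \cite[\S4]{BIPP}. The geodesics through a point $x$ have mass zero: by Poincar\'e recurrence almost all of them contain a second point of $\Gamma x$, and only countably many do. So $d$ is a continuous proper metric, and full support implies that
\begin{equation}\label{eq:straight}
d(x,y)+d(y,u)=d(x,u)\quad\Longleftrightarrow\quad y\in[x,u]\,.
\end{equation}
Put $r:=\Syst(\mu)/2$. Then $d(x,\gamma x)\geq2r$ for $\gamma\neq1$ by \cite[Lemmas~4.5 and~4.7]{BIPP}. Let $\Delta$ be the diameter of $S$ for $d$.

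Fix $x$, and consider the tiling of $\H$ by the translates of the Dirichlet domain
\[
D:=\{y:\,d(x,y)\leq d(\gamma x,y)\text{ for all }\gamma\in\Gamma\}\,.
\]
If $y\in D$, then $[x,y)$ meets no tile other than $D$. Indeed, if $u\in[x,y)\cap\gamma D$, then \eqref{eq:straight} forces $u\in[\gamma x,y]$ and $d(\gamma x,u)=d(x,u)$, whence $\gamma x=x$. It follows that three tiles have at most two common points, since otherwise the segments from their centers would form a planar $K_{3,3}$.

Let $\Phi$ be the set of $\gamma\neq1$ for which $D\cap\gamma D$ is infinite. For each pair $\{\gamma,\gamma^{-1}\}\subset\Phi$ choose $y\in D\cap\gamma D$ lying in no third tile. The paths $[x,y]\cup[y,\gamma x]$ project to simple loops that meet only at their base point. They are essential and pairwise non-homotopic as based loops. By Euler's formula there are at most $6g-3$ of them, so $|\Phi|\leq12g$.

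All but finitely many rays from $x$ meet one of the compact sets $D\cap\gamma D$ with $\gamma\in\Phi$, and hence all rays do. For $\gamma\in\Phi$ let $y^\pm\in D\cap\gamma D$ have the largest and the smallest signed angle from $\gamma x$, as seen from $x$. The segments $[\gamma x,y^\pm]$ lie in $\gamma D$, and every ray that meets $D\cap\gamma D$ meets one of them. We have found at most $24g$ segments, within distance $2\Delta$ of $x$, which together meet every ray from $x$.

Let $y$ lie on such a segment, and put $\tau:=d(\gamma x,y)$. Then $d(x,y)\geq\tau$ because $y\in\gamma D$, and $d(x,y)\geq2r-\tau$ by the triangle inequality. Thus
\[
d(x,y)\geq r+|\tau-r|\,.
\]
Put $\eta:=\log(125g)/r$ and $\delta:=(\log3)/\eta$. For each $j\geq0$ the condition $j\delta\leq|\tau-r|\leq(j+1)\delta$ defines at most two pieces of each segment, of $d$-length at most $\delta$. If $d(x,u)>2\Delta$, then $[x,u]$ meets some piece. By \eqref{eq:straight} the midpoint $y'$ of that piece satisfies
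\[
d(y',u)\leq d(x,u)-r-j\delta+\delta/2\,.
\]

Now fix $o\in\H$ and let $N(t):=\sup_x\#\{\gamma:\,d(x,\gamma o)\leq t\}$. We have shown that
\[
N(t)\leq N(2\Delta)+48g\sum_{j\geq0}N(t-r-j\delta+\delta/2)\,.
\]
Here $r>\delta/2$, $N$ vanishes on negative numbers, and
\[
48g\sum_{j\geq0}e^{-\eta(r+j\delta-\delta/2)}=\frac{72\sqrt3}{125}<1\,.
\]
Induction in steps of $r-\delta/2$ gives $N(t)=O(e^{\eta t})$. Hence $h(\mu)\leq\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:syst}]
The first assertion follows from Theorem~\ref{thm:main} and Lemma~\ref{lem:syst}, as $4\log125<20$.

For the second, let $X_0$ be obtained by gluing opposite sides of the regular hyperbolic $4g$-gon with angles $\pi/2g$. Its circumradius $\varrho$ satisfies $\cosh\varrho=\cot^2(\pi/4g)\geq g^2$, so $\varrho\geq2\log g$. The $4g$ radii cut $X_0$ into regular quadrilaterals, and they join up to a filling geodesic multicurve $\nu$ of length $4g\varrho$. The midlines of the quadrilaterals form a geodesic multicurve $\mu$ with $i(\mu,\nu)=4g$. The complement of $\mu$ consists of two discs, and each arc of $\mu$ borders both. So $i(\mu,c)$ is always positive and even, and $\Syst(\mu)\geq2$.

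The length of $\nu$ has a unique minimum on $\calT(S)$ \cite{Wol}. This minimum is fixed by the rotation of order $4g$ of the polygon. The quotient by the rotation is a triangle orbifold, so its only fixed point in $\calT(S)$ is $X_0$. Hence $\ell_X(\nu)\geq4g\varrho=\varrho\,i(\mu,\nu)$ for every $X$, and
\[
c_1(\mu)\leq\frac1\varrho\leq\frac{\Syst(\mu)}{4\log g}\,.\qedhere
\]
\end{proof}

\section{Hitchin and maximal length functions}\label{sec:weyl}

\begin{proof}[Proof of Corollary~\ref{cor:weyl}]
We return to the notation of \S\ref{ss:weyl}. Let $\Gamma_0$ be a torsion-free normal subgroup of finite index in $\Gamma$, and $S=\Gamma_0\backslash\H$. By \cite{MZ} and \cite[\S7]{BIPP} there is a unique current $\mu$ on $S$ whose intersection function is the restriction of $\|L\|$ to $\Gamma_0$. It has positive systole and is invariant under $\Gamma/\Gamma_0$.

By Theorem~\ref{thm:main} the compact set
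\[
\{X\in\calT(S):\,\ell_X\leq2\,h(\mu)\,i(\mu,\cdot)\}
\]
is not empty, and it is $\Gamma/\Gamma_0$-invariant. Any two points of $\calT(S)$ are joined by a Weil--Petersson geodesic, along which lengths are strictly convex \cite{Wol}. So the set is convex, and the length of a $\Gamma/\Gamma_0$-invariant multicurve has a unique minimum on it. This point is fixed by $\Gamma/\Gamma_0$, and therefore comes from a discrete faithful representation $j$ of $\Gamma$. The desired inequality holds on $\Gamma_0$, and extends to $\Gamma$ by taking powers.

If $\Gamma$ is a triangle group, its Teichm\"uller space is a point, and $\Omega(\Gamma,G)=\partial\calX(\Gamma,G)$ by \cite[Theorem~1.13]{BIPP}.
\end{proof}

\end{document}
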